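\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{chngcntr}
\counterwithin{section}{part}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{warning}[theorem]{Warning}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\abs}[1]{\lvert#1\rvert}
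\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Shared Values and Distinct Zeros Beyond Euler Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Bombieri and Perelli showed that, under mild assumptions, a Dirichlet series has essentially at least linearly many zeros and poles in a disc of radius $r$. For the zeta functions of number theory one expects $r\log r$ of them. We prove this bound for every non-constant rational expression in automorphic L-functions over $\QQ$, their shifts and their derivatives. The degrees are arbitrary, and no unproved hypothesis is used.

This settles, in order of magnitude, the problem of distinct zeros for many series without an Euler product, such as Hurwitz zeta functions with rational parameter and Epstein zeta functions of rational forms of even rank. It also gives Steuding's uniqueness theorem for automorphic L-functions with an exceptional set of optimal size: two of them which share a value outside $o(r\log r)$ points are equal.
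\end{abstract}

\tableofcontents

\part{Introduction}

How close can two different zeta functions come to having the same zeros, or to taking a given value at the same points? Each has about $r\log r$ zeros in the disc $\abs{s}\leq r$. One expects that a positive proportion of these are not shared, unless there is a trivial reason.

For Euler products, this is the problem of \emph{distinct zeros}. Murty and Murty \cite{MM} showed that two functions of the Selberg class cannot differ in only $o(r)$ zeros. Fujii \cite{Fuj} reached the order $r\log r$ for Dirichlet L-functions. Bombieri and Perelli \cite{BP98} reached it for pairs of Euler products that satisfy an orthogonality relation and a strong zero-density hypothesis.

Much less is known once we allow addition. A Hurwitz zeta function with rational parameter is a sum of Euler products, and so is the function $L(s)-a$ whose zeros are the $a$-points of $L$. Here the general theorem of \cite{BP01} gives a bound of essentially linear order. Likewise, Steuding's theorem that an L-function is determined by its $a$-points \cite{Ste} has been corrected and extended many times \cite{Ki,HL,WWY}, but the exceptional sets allowed in the recent paper \cite{KB} have only $o(r)$ points. These results have the advantage of applying to the extended Selberg class.

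We will obtain the order $r\log r$ for all functions built from automorphic L-functions by algebraic operations. The results are stated in Section~\ref{sect:summary}. Section~\ref{sect:speculation} describes what we do not prove, and Section~\ref{sect:structure} is a guide to the proofs.

\section{Summary of Results} \label{sect:summary}

\subsection{Zeros and Poles}

Let $T(r,f)$ be the Nevanlinna characteristic of a meromorphic function $f$ on $\CC$. We call $f$ \emph{small} if $T(r,f)=o(r\log r)$. The small functions form a field $\cK$, closed under differentiation. It contains the rational functions and the exponential polynomials $\sum c_je^{\lambda_js}$.

By a \emph{cuspidal L-function} we mean the finite part $L(s,\pi)$ of the standard L-function of a cuspidal automorphic representation $\pi$ of some $\GL_d$ over $\QQ$. We do not ask that $\pi$ be unitary, so all of the shifts $L(s+c,\pi)$ with $c\in\CC$ are included. Let $\cL$ be the field generated over $\cK$ by the cuspidal L-functions and all of their derivatives.

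\begin{theorem}[Proved in Section~\ref{sect:divisors}] \label{thm:main}
Let $R\in\cL$ be a function which is not small. Then there is $c>0$ such that, for all large $r$, at least $c\,r\log r$ distinct points of the disc $\abs{s}\leq r$ are zeros or poles of $R$.
\end{theorem}

The order of magnitude is exact, because $T(r,R)=O(r\log r)$ for all $R\in\cL$. The hypothesis can be checked formally, by the following result.

\begin{theorem}[Theorem~\ref{thm:independence} and Claim~\ref{claim:automorphic}] \label{thm:intro_independence}
The cuspidal L-functions and their derivatives are algebraically independent over $\cK$.
\end{theorem}

\begin{remark}
Independence theorems of this kind go back to Ostrowski \cite{Ost} and Voronin \cite{Vor}. The closest one known to us is that of Chiang and Feng \cite{CF}, for the shifts of $\zeta(s)$ and coefficients of characteristic $o(r)$.
\end{remark}

\subsection{Series Without an Euler Product}

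We say that two meromorphic functions \emph{differ substantially} if, for some $c>0$ and all large $r$, their orders of vanishing are different at $c\,r\log r$ or more points of the disc $\abs{s}\leq r$.

\begin{corollary} \label{cor:sums}
Let $Z_1,Z_2$ be non-zero elements of the ring generated by the cuspidal L-functions and the exponential polynomials. Then either $Z_1/Z_2$ is a quotient of exponential polynomials, or $Z_1$ and $Z_2$ differ substantially.
\end{corollary}

This ring contains the Dirichlet series of every holomorphic modular form of positive integral weight on $\Gamma_1(N)$, whether or not it is an eigenform. Hence it contains the Epstein zeta functions of positive definite rational forms of even rank. It also contains the Hurwitz zeta functions with rational parameter, for which we determine the exceptions in Example~\ref{example:hurwitz}.

\subsection{Shared Values}

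\begin{corollary} \label{cor:sharing}
Let $F_1,F_2$ be non-empty finite products of cuspidal L-functions, and let $a_1,a_2$ be constants, or more generally small functions. Then $F_1-a_1$ and $F_2-a_2$ differ substantially, unless $F_1=F_2$ and $a_1=a_2$.
\end{corollary}

Selberg \cite{Sel} expected that for $a\neq0$, very few $a$-points lie on the critical line. Lester \cite{Les} proved that at most half of them do in the case of $\zeta(s)$. We get a weaker saving, but in every degree.

\begin{corollary} \label{cor:line}
Let $\pi$ be a unitary cuspidal representation of $\GL_d$ over $\QQ$, and let $a\neq0$. Let $n_0(r)$ be the number of distinct solutions of $L(s,\pi)=a$ with $\re s=1/2$ and $\abs{s}\leq r$. Then
\[
\limsup_{r\to\infty}\frac{1}{r\log r}\int_0^r n_0(x)\frac{dx}{x}<\frac{d}{\pi}.
\]
\end{corollary}

The constant on the right is the one that appears when all of the $a$-points are counted; see Chapter~7 of \cite{Ste}.

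\section{Speculation for Other Dirichlet Series} \label{sect:speculation}

Nothing in this section is proved. Our argument applies to any family of Euler products satisfying a weak form of Selberg's orthogonality relations (Definition~\ref{def:admissible}). It is natural to ask whether Corollary~\ref{cor:sharing} holds, for non-zero constant values, for all functions of positive degree in the extended Selberg class, normalized to have first coefficient $1$. The method does not reach this, since it needs the series to be assembled from Euler products.

\begin{warning}
Theorem~\ref{thm:main} counts zeros and poles together. It does not show that a quotient of two cuspidal L-functions has infinitely many poles when the numerator has the larger degree. Moreover, the proof is by contradiction, and gives no value for $c$.
\end{warning}

\section{Structure of the Paper} \label{sect:structure}

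Part~\ref{part:local} studies an approximate relation at a large height, in a thin neighborhood of a critical line. Its outcome is Proposition~\ref{prop:descent}. Part~\ref{part:global} applies this to one critical line after another to prove independence, and then deduces the other results by Nevanlinna theory.

\part{Local Theory} \label{part:local}

\section{Introduction}

Here is the idea of the proof. Suppose that some Euler products satisfy a relation with small coefficients. Near the critical line, at height $H$, a small function hardly changes over distances comparable to $1/\log H$. Short sums over primes change randomly on a slightly larger scale. So the coefficients should be unable to keep up with the primes.

The usual way to bring in short sums over primes, following Selberg \cite{Sel} and Bombieri and Hejhal \cite{BH}, is to approximate each L-function by a truncated Euler product. This is the step that needs a zero-density estimate.

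We will instead truncate far to the right, where all the series converge absolutely. The relation then becomes an entire function which is extremely close to zero there. We carry this smallness to the critical line by the two-constants theorem, as in the classical proofs of Ostrowski's overconvergence theorem. The L-functions themselves, and their zeros, never enter.

\section{Prerequisites}

\subsection{Euler Products}

For $\lambda,b\in\CC^k$ we write $\lambda\cdot b=\sum\lambda_jb_j$. All norms are Euclidean.

\begin{definition} \label{def:admissible}
Let $\alpha\in\RR$, and let
\[
F_j(s)=\exp\sum_{n\geq2}b_j(n)n^{-s},\qquad b(n)=(b_1(n),\dots,b_k(n)).
\]
The family $F_1,\dots,F_k$ is \emph{orthogonal at $\alpha$} if there are $\delta,c_1,c_2>0$ such that:
\begin{enumerate}
\item[(O1)] The function $b$ is supported on prime powers, and $\norm{b(n)}=O(n^{\alpha-\delta})$.
\item[(O2)] For all unit vectors $\lambda\in\CC^k$ and all sufficiently small $\kappa>0$,
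\[
c_1\leq\kappa^2\sum_n\frac{\abs{\lambda\cdot b(n)}^2(\log n)^2}{n^{2\alpha+2\kappa}}\leq c_2.
\]
\end{enumerate}
A finite family is \emph{admissible} if it is a disjoint union of families which are orthogonal at distinct points $\alpha_1>\dots>\alpha_J$.
\end{definition}

\begin{recollection} \label{recall:mean_value}
By the mean value theorem \cite{MV}, if $Y\leq H$ then the mean square of $\sum_{n\leq Y}c(n)n^{-it}$ over any interval of length $H$ is $O(\sum\abs{c(n)}^2)$.
\end{recollection}

\subsection{The Setting} \label{subsect:setting}

If $V$ is a vector of entire functions without a common zero, then $\log\norm{V}$ is smooth and subharmonic. We denote its Riesz measure by
\[
\mu_V=\frac{1}{2\pi}\Delta\log\norm{V}.
\]
The potential theory that we use can be found in \cite{Ran}.

For the rest of this part, we fix an admissible family $(F_j)$ and a vector $A=(A_\iota)$ of entire functions without a common zero. The height $H$ tends to infinity along a sequence. We are given numbers $\Lambda=\Lambda(H)$ such that
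\begin{equation} \label{eq:setting}
\sqrt{\log H}\leq\Lambda=o(\log H),\qquad \mu_A(\{\abs{s}\leq4H\})=O(\Lambda H).
\end{equation}
Define $Y$ by $\log Y=\sqrt{\Lambda\log H}$. Thus $\Lambda=o(\log Y)$ and $Y=H^{o(1)}$.

We regard $t$ as a random variable, uniformly distributed in $[H,2H]$. A statement holds for \emph{most} $t$ if its probability tends to $1$.

\begin{construction} \label{const:truncation}
Fix an integer $m_0\geq0$. For $0\leq m\leq m_0$, let
\[
D_{j,m}(s)=\sum_{n\leq Y}b_j(n)(-\log n)^{m+1}n^{-s}
\]
be the truncation of the $m$-th derivative of $F_j'/F_j$. Let $D^{(h)}$ be the vector of those $D_{j,m}$ for which $F_j$ belongs to the family at $\alpha_h$.

An \emph{expression of level $h$} is a function
\[
\sum_\iota A_\iota\,P_\iota\big(D^{(h)},\dots,D^{(J)}\big),
\]
where the $P_\iota$ are complex polynomials that do not depend on $H$. For $h=J+1$, the $P_\iota$ are constants.
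\end{construction}

\begin{definition}
An expression $E$ is \emph{$L$-negligible on the line $\beta$} if, for most $t$,
\[
\abs{E(\beta+it)}<e^{-L}\norm{A(\beta+it)}.
\]
Both $L$ and $\beta$ may depend on $H$.
\end{definition}

\section{Descent} \label{sect:descent}

We will show that negligibility passes from an expression to its coefficients. Let $1\leq h\leq J$, put $\alpha=\alpha_h$, and write an expression of level $h$ as
\[
E=\sum_{\nu=1}^{\ell}B_\nu\,M_\nu\big(D^{(h)}\big).
\]
Here the $M_\nu$ are distinct monomials, and the $B_\nu$ are expressions of level $h+1$.

\begin{proposition} \label{prop:descent}
Suppose that $\Lambda=o(L)$ and $L\leq\log Y$, and that $\beta-\alpha$ lies between two positive constants. Put
\[
L'=\Lambda^{2/3}L^{1/3},\qquad\kappa=\Lambda^{-1/3}L^{-2/3}.
\]
If $E$ is $L$-negligible on the line $\beta$, then every $B_\nu$ is $L'$-negligible on the line $\alpha+2\kappa$.
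\end{proposition}

The parameters are chosen so that
\begin{equation} \label{eq:parameters}
\Lambda=o(L'),\quad \kappa L'\to0,\quad \kappa L\to\infty,\quad \kappa\log Y\to\infty,\quad \log(1/\kappa)=o(\Lambda).
\end{equation}
In particular $\kappa\to0$.

\begin{construction} \label{const:rescale}
Let $X$ be the vector obtained from $D^{(h)}$ by replacing each $D_{j,m}$ with $\kappa^{m+1}D_{j,m}$. Then $M_\nu(D^{(h)})=\kappa^{-w_\nu}M_\nu(X)$ for some integers $w_\nu\geq0$. Set
\[
V=\big(\kappa^{-w_1}B_1,\dots,\kappa^{-w_\ell}B_\ell,\;e^{-L'}A\big).
\]
This vector is entire and has no zeros, and $E=\sum_{\nu\leq\ell}V_\nu M_\nu(X)$. We will study it on the rectangle
\[
\Omega=\{\alpha+\kappa<\re s<\beta,\ H<\im s<2H\},
\]
at the $\ell$ random points
\[
s_x=\alpha+x\kappa+it,\qquad x=2,\dots,\ell+1.
\]
\end{construction}

The proposition rests on three claims. The first says that the coefficients are the same at all of the points $s_x$. The second says that the relation holds at these points. The third says that the resulting linear system is non-degenerate.

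\begin{claim} \label{claim:freeze}
There is a holomorphic function $g$ on $\Omega$ such that $\widehat V=e^{-g}V$ satisfies $\norm{\widehat V}\leq1$ on $\Omega$, and such that the unit vector $v=\widehat V(s_2)/\norm{\widehat V(s_2)}$ satisfies
\[
\widehat V(s_x)-v\to0\quad\text{in probability},\qquad x=2,\dots,\ell+1.
\]
\end{claim}

\begin{claim} \label{claim:propagate}
Let $\widehat E=e^{-g}E$. Then $\widehat E(s_x)\to0$ in probability, for $x=2,\dots,\ell+1$.
\end{claim}

\begin{claim} \label{claim:gauss}
Every subsequence of heights has a further subsequence along which the random vector $(X(s_2),\dots,X(s_{\ell+1}))$ converges in law to a Gaussian vector that has a density.
\end{claim}

We grant these for the moment.

\begin{proof}[Proof of Proposition~\ref{prop:descent}]
Consider the $\ell\times\ell$ matrix $\mathbf M=(M_\nu(X(s_x)))_{x,\nu}$. Its determinant is a non-zero polynomial in the entries of the vectors $X(s_x)$. Indeed, different rows involve different variables, so different permutations contribute different monomials. By Claim~\ref{claim:gauss}, the matrix $\mathbf M$ is therefore invertible for most $t$, and both $\mathbf M$ and $\mathbf M^{-1}$ are bounded in probability.

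Write $v=(v',v'')$, where $v'$ consists of the first $\ell$ coordinates. Since
\[
\widehat E(s_x)=\sum_{\nu\leq\ell}\widehat V_\nu(s_x)M_\nu(X(s_x)),
\]
Claims~\ref{claim:freeze} and~\ref{claim:propagate} give $\mathbf Mv'\to0$ in probability. Hence $v'\to0$ in probability, and so $\norm{v'}<\norm{v''}$ for most $t$. But $v$ is proportional to $V(s_2)$, and thus
\[
\abs{B_\nu(s_2)}\leq\kappa^{-w_\nu}\abs{B_\nu(s_2)}<e^{-L'}\norm{A(s_2)}
\]
for most $t$.
\end{proof}

\section{Freezing the Coefficients}

In this section we prove Claim~\ref{claim:freeze}. The point is that $\log\norm{V}$ is nearly harmonic on the scale $\kappa$, and a holomorphic vector with this property has a nearly constant direction. The entries $e^{-L'}A$ were added to $V$ in order to make the following estimate possible.

\begin{claim} \label{claim:mass}
We have $\mu_V(\Omega)=O(L'H)$.
\end{claim}

\begin{proof}
Fix $\eta>0$, with $\alpha-\eta>\alpha_{h+1}$ if $h<J$. Let
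\[
\Omega'=\{\alpha-\eta<\re s<\beta+1,\ H-1<\im s<2H+1\}.
\]
The function $u=\log\norm{V}-\log\norm{A}$ satisfies
\[
-L'\leq u\leq C\log(1/\kappa)+C\log\Big(2+\sum_{h'>h}\norm{D^{(h')}}^2\Big)
\]
for a constant $C$. By (O2) and Recollection~\ref{recall:mean_value}, each $D^{(h')}$ with $h'>h$ has uniformly bounded mean square on the vertical segments of $\Omega'$. So $\iint_{\Omega'}\abs{u}=O(L'H)$, by~\eqref{eq:parameters}.

Choose a smooth function $0\leq\psi\leq1$ supported in $\Omega'$, with $\psi=1$ on $\Omega$ and $\Delta\psi=O(1)$. Integrating by parts and using~\eqref{eq:setting}, we get
\[
\mu_V(\Omega)\leq\int\psi\,d\mu_A+\frac{1}{2\pi}\iint u\,\Delta\psi=O(\Lambda H)+O(L'H).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:freeze}]
Let $z^*$ denote the reflection of $z$ in the line $\re s=\alpha+\kappa$, and put
\[
\Pi(s)=\int_\Omega\log\left|\frac{s-z^*}{s-z}\right|d\mu_V(z).
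\]
On $\Omega$ we have $\Pi\geq0$, and $\log\norm{V}+\Pi$ is harmonic. Since $\Omega$ is simply connected, the latter is the real part of a holomorphic function $g$. Then
\[
\norm{\widehat V}=e^{-\Pi}\leq1.
\]

For $y,y'>0$ one has
\[
\int_\RR\log\left|\frac{y+y'+i\tau}{y-y'+i\tau}\right|d\tau=2\pi\min(y,y').
\]
The point $s_2$ is at distance $\kappa$ from the left edge of $\Omega$. So the expectation of $\Pi(s_2)$ is at most $2\pi\kappa\,\mu_V(\Omega)/H=O(\kappa L')$, which tends to $0$. It follows that $\norm{\widehat V(s_2)}\to1$ in probability.

Now let $t\in[H+1,2H-1]$. The function $1-\re\langle\widehat V(s),v\rangle$ is harmonic and non-negative on $\Omega$, and its value at $s_2$ is $1-\norm{\widehat V(s_2)}$. Apply Harnack's inequality in the right half-disc of radius $(\ell+1)\kappa$ around $\alpha+\kappa+it$. By scale invariance, the constant depends only on $\ell$. We obtain
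\[
\norm{\widehat V(s_x)-v}^2\leq2-2\re\langle\widehat V(s_x),v\rangle=O\big(1-\norm{\widehat V(s_2)}\big),
\]
and the right hand side tends to $0$ in probability.
\end{proof}

\section{Propagation of Smallness}

We now move the bound on $E$ from the right edge of $\Omega$ to the points $s_x$. These points are very close to the left edge, so only a fraction of order $\kappa$ of the exponent $L$ survives. This is enough, since $\kappa L\to\infty$.

\begin{proof}[Proof of Claim~\ref{claim:propagate}]
The function $\log(1+\norm{X}^2)$ is bounded and subharmonic on the half-plane $\re s\geq\alpha+\kappa$. It is therefore majorized by the Poisson integral $q\geq0$ of its boundary values.

By Recollection~\ref{recall:mean_value}, the mean square of $X$ over any boundary segment of length $H$ is bounded by a constant times
\[
\sum_{m\leq m_0}\sum_n\frac{\norm{b(n)}^2(\kappa\log n)^{2m+2}}{n^{2\alpha+2\kappa}},
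\]
where $b$ belongs to the family at $\alpha$. This is $O(1)$, by (O2) with $\kappa/2$ in place of $\kappa$. Averaging against the Poisson kernel, we see that $q(s_x)$ has bounded expectation.

Because $\norm{\widehat V}\leq1$, there is a constant $C\geq1$ such that $\abs{\widehat E}\leq C(1+\norm{X}^2)^C$ on $\Omega$. Thus
\[
w=\log\abs{\widehat E}-Cq-\log C
\]
is subharmonic and non-positive on $\Omega$. We also have
\[
\abs{\widehat E}\leq\frac{\abs{E}}{\norm{V}}\leq e^{L'}\frac{\abs{E}}{\norm{A}},
\]
and the right hand side is continuous on $\CC$. Let $\mathcal G$ be the open set of those $\tau\in(H,2H)$ for which $\abs{E}<e^{-L}\norm{A}$ at $\beta+i\tau$. For large $H$, the upper limit of $w$ at each such boundary point is at most $L'-L\leq-L/2$.

By hypothesis, $\mathcal G$ has measure $(1-o(1))H$. Hence most $t$ lie in $[H+1,2H-1]$ and have the property that $\mathcal G_t=\mathcal G\cap(t-\frac12,t+\frac12)$ has measure at least $\frac12$. Fix such a $t$. Let $\Omega_t$ be the part of $\Omega$ where $\abs{\im s-t}<1$, and let $\omega$ be the harmonic measure of $\beta+i\mathcal G_t$ in $\Omega_t$. The two-constants theorem gives $w\leq-\frac12L\omega$ on $\Omega_t$.

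It remains to bound $\omega(s_x)$ from below. The width of $\Omega_t$ lies between two positive constants, so its Poisson kernel at the center is bounded below on the middle half of the right edge. Thus $\omega$ is bounded below at the center of $\Omega_t$. Take a disc of fixed small radius in $\Omega_t$, tangent to the left edge at $\alpha+\kappa+it$. By Harnack's inequality, $\omega$ is bounded below at the center of this disc. A second application, inside the disc, gives $\omega(s_x)\geq c\kappa$ with $c>0$ independent of $H$ and $t$.

We conclude that for most $t$,
\[
\log\abs{\widehat E(s_x)}\leq\log C+Cq(s_x)-\tfrac12c\,\kappa L.
\]
The right hand side tends to $-\infty$ in probability.
\end{proof}

\section{The Gaussian Limit}

The convergence in Claim~\ref{claim:gauss} is the usual moment computation for short sums over primes, as in \cite{Sel,BH}. What needs attention is the non-degeneracy of the limit, since (O2) is only a pair of inequalities.

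\begin{proof}[Proof of Claim~\ref{claim:gauss}]
Put $u_n=\kappa\log n$. A non-zero complex linear functional of our random vector has the form
\[
S=\sum_{n\leq Y}c(n)n^{-it},\qquad c(n)=\frac{u_n\,\varphi(u_n)\cdot b(n)}{n^\alpha},\qquad\varphi(u)=\sum_{m,x}\lambda_{m,x}u^me^{-xu},
\]
where the vectors $\lambda_{m,x}\in\CC^k$ are fixed and not all zero. Since $x\geq2$, we have $\norm{\varphi(u)}=O(e^{-u})$. Condition (O2) says that for fixed $y>0$, every unit vector $\xi$ and large $H$,
\begin{equation} \label{eq:laplace}
c_1y^{-2}\leq\sum_n\abs{\xi\cdot b(n)}^2\,\frac{u_n^2e^{-2yu_n}}{n^{2\alpha}}\leq c_2y^{-2}.
\end{equation}
So $\sum_{n\leq Y}\abs{c(n)}^2$ is a bounded sequence of Hermitian forms in $\lambda=(\lambda_{m,x})$. Pass to a subsequence along which it converges to a form $Q(\lambda)$.

We first show that $\re S$ tends in law to a centered Gaussian of variance $Q(\lambda)/2$. Let the $z_p$ be independent and uniform on the unit circle, and put
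\[
S^*=\sum_pS_p,\qquad S_p=\sum_{p^e\leq Y}c(p^e)z_p^e.
\]
Expand a fixed moment of $S$ and $\overline S$, of total degree $f$. The terms of frequency zero give the corresponding moment of $S^*$. The other frequencies are at least $\frac12Y^{-f}$ in absolute value, and $\sum\abs{c(n)}=O(Y)$. So the remaining terms contribute $O(Y^{2f}/H)=o(1)$.

The variables $\re S_p$ are independent and centered, with total variance $\frac12\sum\abs{c(n)}^2$. By (O1), they are uniformly bounded by
\[
O\Big(\kappa\sum_{e\geq1}e\,(\log p)\,p^{-e\delta}\Big)=O(\kappa).
\]
Therefore $\re S^*$ obeys the central limit theorem. Its exponential moments are bounded, so all of its moments converge as well. The method of moments now gives the assertion for $\re S$. By the Cram\'er--Wold theorem, our vector converges to a Gaussian, which has a density provided that $Q$ is positive definite.

Let us show that $Q(\lambda)>0$. After scaling $\lambda$, the dominant term of $\varphi$ gives
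\[
u^{-m}e^{xu}\varphi(u)\to\xi\qquad(u\to\infty)
\]
for some $m,x$ and some unit vector $\xi$. Given $\eta>0$, there is thus $U_0\geq1$ such that whenever $u_n\geq U_0$,
\[
\abs{\xi\cdot b(n)}^2\leq2e^{2xu_n}\abs{\varphi(u_n)\cdot b(n)}^2+2\eta^2\norm{b(n)}^2.
\]
Fix $y>0$ and $U_1>U_0$. Multiply this by $u_n^2e^{-2yu_n}n^{-2\alpha}$, and sum over $U_0\leq u_n\leq U_1$. All such $n$ are at most $Y$ for large $H$, because $\kappa\log Y\to\infty$. On the left, we estimate the omitted ranges $u_n<U_0$ and $u_n>U_1$ by~\eqref{eq:laplace} with the parameters $1$ and $y/2$, respectively. In the limit we obtain
\[
c_1y^{-2}-c_2e^{2U_0}-4c_2y^{-2}e^{-yU_1}\leq2e^{2xU_1}Q(\lambda)+2\eta^2kc_2y^{-2}.
\]
Choose $\eta$ small, then $y$ small, and then $U_1$ large, so that each of the three terms containing $c_2$ is at most $c_1y^{-2}/4$. This forces $Q(\lambda)>0$.
\end{proof}

\part{Global Theory} \label{part:global}

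\section{Introduction}

We now return to meromorphic functions on the whole plane. Section~\ref{sect:globalization} shows that a relation with small coefficients puts us in the setting of Part~\ref{part:local}, and derives a contradiction. Section~\ref{sect:divisors} passes from independence to zeros and poles, and Section~\ref{sect:corollaries} proves the corollaries.

\begin{recollection}
We use the notation $T=m+N$ of Nevanlinna theory, and write $\overline N$ for the counting function without multiplicities. Besides the first main theorem, we need the following facts from Chapter~2 of \cite{Hay}, for non-constant $f$ and $r\geq2$. The lemma on the logarithmic derivative gives
\[
m(r,f'/f)=O(\log^+T(2r,f)+\log r).
\]
If $f$ has finite order and $c\neq0$, the second main theorem gives
\[
T(r,f)\leq\overline N(r,f)+\overline N(r,1/f)+\overline N(r,1/(f-c))+O(\log r).
\]
\end{recollection}

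\section{Globalization} \label{sect:globalization}

Since we want lower bounds for all large $r$, we must allow functions that are small only along a sequence of radii.

\begin{definition}
Let $\rr=(r_i)$ be a sequence tending to infinity. Let $\cK_\rr$ consist of the meromorphic functions $f$ on $\CC$ such that $T(\eta r_i,f)=o(r_i\log r_i)$ for some $\eta>0$. Let $\cA_\rr$ consist of the meromorphic functions on $\CC$ that satisfy a non-trivial algebraic differential equation over $\cK_\rr$. Define $\cA$ in the same way, starting from $\cK$.
\end{definition}

The lemma on the logarithmic derivative shows that the field $\cK_\rr$ is closed under differentiation. Hence $\cA_\rr$ is a differential field too, and it contains $\cA$. We call a family of functions \emph{differentially independent} over a field if the functions and all of their derivatives are algebraically independent over it.

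\begin{theorem} \label{thm:independence}
An admissible family $F_1,\dots,F_k$, considered on the half-plane $\re s>\alpha_1+1$, is differentially independent over $\cA_\rr$ for every $\rr$.
\end{theorem}

It is enough to treat logarithmic derivatives, over the smaller field.

\begin{proposition} \label{prop:log_independence}
The functions $G_j=F_j'/F_j$ are differentially independent over $\cK_\rr$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:independence}]
We use the differential transcendence degree, which is additive in towers (Chapter~II of \cite{Kol}). The differential field generated by $\cA_\rr$ and the $F_j$ contains the $G_j$, so it has degree at least $k$ over $\cK_\rr$. The field $\cA_\rr$ has degree $0$ over $\cK_\rr$. Thus the $k$ functions $F_j$ generate an extension of $\cA_\rr$ of degree at least $k$, and must be differentially independent over it.
\end{proof}

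\begin{proof}[Proof of Proposition~\ref{prop:log_independence}]
Suppose that
\[
\sum_\iota f_\iota\,P_\iota\big(G_j^{(m)}:j\leq k,\ m\leq m_0\big)=0,
\]
where the $P_\iota$ are distinct monomials and the $f_\iota\in\cK_\rr$ are non-zero. Let $H$ run over the numbers $\eta r_i/8$, for a sufficiently small fixed $\eta$. Then
\[
\Lambda=\sqrt{\log H}+\frac1H\sum_\iota T(8H,f_\iota)=o(\log H).
\]

Choose a meromorphic function $\phi$ such that the functions $A_\iota=\phi f_\iota$ are entire and have no common zero. Then $N(r,1/\phi)\leq\sum N(r,f_\iota)$ for $r\geq1$. By Jensen's formula, the mean $I(r)$ of $\log\norm{A}$ over the circle $\abs{s}=r$ satisfies
\[
I(r)\leq\sum_\iota m(r,f_\iota)+N(r,1/\phi)+O(1)\leq\sum_\iota T(r,f_\iota)+O(1).
\]
On the other hand, $rI'(r)=\mu_A(\{\abs{s}\leq r\})$. Therefore
\[
\mu_A(\{\abs{s}\leq4H\})\log2\leq I(8H)-I(1)=O(\Lambda H),
\]
and~\eqref{eq:setting} holds.

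Let $E$ be the expression of level $1$ obtained from $\sum A_\iota P_\iota(G_j^{(m)})$ by replacing each $G_j^{(m)}$ with its truncation $D_{j,m}$. On the line $\beta_1=\alpha_1+3$, these functions are bounded and differ by $o(1/Y)$, by (O1). So $E$ is $L_1$-negligible on this line, with $L_1=\log Y$.

We now apply Proposition~\ref{prop:descent} for $h=1,\dots,J$. At the $h$-th step we have finitely many expressions of level $h$, all of which are $L_h$-negligible on a line $\beta_h$. We replace them with their coefficients with respect to $D^{(h)}$. These are all $L_{h+1}$-negligible on one line $\beta_{h+1}=\alpha_h+o(1)$, where $L_{h+1}=\Lambda^{2/3}L_h^{1/3}$. We still have $\Lambda=o(L_{h+1})$ and $L_{h+1}\leq\log Y$. If $h<J$, then $\alpha_h>\alpha_{h+1}$, so the hypotheses hold at the next step.

After the last step, the expressions that remain are the functions $A_\iota$ themselves. Thus there are points at which $\abs{A_\iota}<e^{-L_{J+1}}\norm{A}$ for every $\iota$. This is impossible once $L_{J+1}$ is large.
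\end{proof}

\section{Independence and Divisors} \label{sect:divisors}

A function with few zeros and poles need not be small, as $\Gamma(s)$ shows. However, if it has finite order, then its logarithmic derivative is small. This is why we proved independence over $\cA_\rr$.

\begin{theorem} \label{thm:divisors}
Let $F=(F_1,\dots,F_k)$ be an admissible family of functions that continue meromorphically to $\CC$. Let $P,Q$ be non-zero differential polynomials over $\cA$ which are not proportional over $\cA$. If $R=P(F)/Q(F)$ has finite order, then
\[
\liminf_{r\to\infty}\frac{\overline N(r,R)+\overline N(r,1/R)}{r\log r}>0.
\]
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:independence}, neither $P(F)$ nor $Q(F)$ vanishes identically. Suppose that the ratio tends to $0$ along a sequence $\rr$. Since $R$ has finite order,
\[
T(r,R'/R)\leq\overline N(r,R)+\overline N(r,1/R)+O(\log r).
\]
So $R'/R\in\cK_\rr$, and hence $R\in\cA_\rr$. Now $P-RQ$ is a differential polynomial over $\cA_\rr$ that vanishes at $F$. By Theorem~\ref{thm:independence}, it is the zero polynomial. Comparing coefficients shows that $R\in\cA$, so $P$ and $Q$ are proportional over $\cA$, contrary to the hypothesis.
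\end{proof}

We still have to check that automorphic L-functions qualify.

\begin{claim} \label{claim:automorphic}
Any finite family of distinct cuspidal L-functions is admissible.
\end{claim}

\begin{proof}
Each member is a real shift of the L-function of a unitary representation. So it is enough to show that the L-functions of pairwise non-isomorphic unitary cuspidal representations $\pi_1,\dots,\pi_k$ are orthogonal at $1/2$.

We have $b_j(p^e)=a_j(p^e)/e$, where $a_j(p^e)$ is the sum of the $e$-th powers of the local parameters of $\pi_j$ at $p$. For $\GL_d$, these parameters have absolute value at most $p^{1/2-1/(d^2+1)}$, by the appendix of \cite{RS}. This gives (O1). In fact, $a_j(n)=O(n^{1/2-\delta})$ for some $\delta>0$.

Let $\Sigma$ be the set of primes at which some $\pi_j$ is ramified. The partial Rankin--Selberg product $L^\Sigma(s,\pi_i\times\widetilde\pi_j)$ converges absolutely for $\re s>1$, and continues meromorphically. At $s=1$ it has a simple pole if $i=j$, and is holomorphic and non-zero otherwise \cite{JS,Sha}. Taking the second derivative of its logarithm, we get for unit vectors $\lambda$:
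\[
\sum_{p\notin\Sigma}\sum_{e\geq1}e\,\frac{\abs{\lambda\cdot a(p^e)}^2(\log p)^2}{p^{e(1+2\kappa)}}=\frac{1}{4\kappa^2}+O(1).
\]
The sum in (O2) is the same sum, taken over all primes and without the factor $e$. In both sums, the terms with $p\in\Sigma$ or $e>1/\delta$ contribute $O(1)$. In the other terms, the factor $e$ is bounded. This gives (O2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A cuspidal L-function has at most one pole, grows polynomially in vertical strips, and satisfies a functional equation \cite{GJ}. By Stirling's formula, its characteristic is $O(r\log r)$. The same bound then holds for every element of $\cL$.

Write $R=P(F)/Q(F)$, with $P,Q$ differential polynomials over $\cK$. If $P$ and $Q$ were proportional, then $R$ would be the ratio of two of their coefficients, and so would be small. Thus Theorem~\ref{thm:divisors} applies, and
\[
W(r)=\overline N(r,R)+\overline N(r,1/R)
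\]
lies between $c\,r\log r$ and $C\,r\log r$ for large $r$. Let $n(r)$ be the number of distinct zeros and poles of $R$ in $\abs{s}\leq r$. For $0<\eta<1$, we have
\[
n(r)\log(1/\eta)\geq W(r)-W(\eta r)\geq(c-C\eta)\,r\log r
\]
for large $r$. Taking $\eta=c/(2C)$ finishes the proof.
\end{proof}

\section{Corollaries} \label{sect:corollaries}

\subsection{Distinct Zeros and Shared Values}

\begin{proof}[Proof of Corollary~\ref{cor:sums}]
Write $Z_1=P(F)$ and $Z_2=Q(F)$, where $F$ is a family of distinct cuspidal L-functions and the coefficients of $P,Q$ are exponential polynomials. If $R=Z_1/Z_2$ is not small, we apply Theorem~\ref{thm:main}. If it is small, then $P=RQ$ by Theorem~\ref{thm:intro_independence}, and $R$ is the ratio of two coefficients.
\end{proof}

\begin{example} \label{example:hurwitz}
Let $a/q$ and $a'/q'$ be distinct reduced fractions in $(0,1]$. We claim that $\zeta(s,a/q)$ and $\zeta(s,a'/q')$ differ substantially, unless the two fractions are $1/2$ and $1$. Indeed,
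\[
\zeta(s,a/q)=\frac{q^s}{\varphi(q)}\sum_\chi\overline\chi(a)\prod_{p\mid q}\big(1-\chi(p)p^{-s}\big)L(s,\chi),
\]
where $\varphi$ is now Euler's function, and $\chi$ runs over the primitive characters of conductor dividing $q$. By the proof above, we only need to consider the case where the two vectors of coefficients are proportional.

The same characters must then occur in both sums. So either $q=q'$ or, up to order, $q'=2q$ with $q$ odd. In the first case $\chi(a)=\chi(a')$ for all $\chi$, so $a=a'$. In the second, $\chi(a)\overline\chi(a')(1-\chi(2)2^{-s})$ does not depend on $\chi$. This forces $\chi(2)=1$ for all $\chi$, and thus $q=1$. The exception is genuine, as $\zeta(s,1/2)=(2^s-1)\zeta(s)$.
\end{example}

\begin{proof}[Proof of Corollary~\ref{cor:sharing}]
By Theorem~\ref{thm:main}, we may assume that
\[
F_1-a_1=R\,(F_2-a_2)
\]
with $R$ small. Both $F_1$ and $F_2$ are non-constant monomials in cuspidal L-functions. By Theorem~\ref{thm:intro_independence}, we may compare coefficients. This gives $F_1=F_2$, $R=1$ and $a_1=a_2$.
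\end{proof}

\subsection{Values on the Critical Line}

For the last corollary we use a coefficient that lies in $\cA$ but is not small.

\begin{proof}[Proof of Corollary~\ref{cor:line}]
Put $F(s)=L(s,\pi)$, and write the functional equation as
\[
F(s)=\gamma(s)\overline{F(1-\overline s)}.
\]
The factor $\gamma$ is an exponential times a quotient of products of Gamma functions. It has order $1$, and $O(r)$ zeros and poles in $\abs{s}\leq r$. So $\gamma'/\gamma$ is small, and $\gamma\in\cA$. Stirling's formula gives $T(r,\gamma)=\frac d\pi r\log r+O(r)$. Away from its possible pole, $F$ grows polynomially on $\re s\geq1/2$, and hence $T(r,F)\leq T(r,\gamma)+O(\log r)$.

Let $\varepsilon=a/\overline a$. The two main theorems of Nevanlinna theory give
\[
N\Big(r,\frac1{\gamma-\varepsilon}\Big)=T(r,\gamma)+O(r),\qquad N\Big(r,\frac1{F-a}\Big)\leq T(r,\gamma)+O(\log r).
\]
It follows that $R=(F-a)/(\gamma-\varepsilon)$ satisfies $N(r,1/R)\leq N(r,R)+O(r)$. Applying Theorem~\ref{thm:divisors} to $R$, we get $N(r,R)\geq c\,r\log r$ for some $c>0$ and all large $r$.

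Finally, if $F(s)=a$ and $\re s=1/2$, then the functional equation gives $\gamma(s)=\varepsilon$. Each such point therefore cancels a zero of the denominator of $R$. We conclude that
\[
\int_0^rn_0(x)\frac{dx}{x}\leq N\Big(r,\frac1{\gamma-\varepsilon}\Big)-N(r,R)+O(\log r)\leq\Big(\frac d\pi-c\Big)r\log r+O(r).\qedhere
\]
\end{proof}

\end{document}
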